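\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\CP{{\bf CP}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\Qq{{\mathcal Q}}
\def\vf{\varphi}
\def\ga{\gamma}
\def\om{\omega}
\def\ep{\epsilon}
\def\Fix{{\rm Fix}}
\def\Spec{{\rm Spec}}
\def\hb{\hfill$\blacksquare$}

\title[The Hofer--Zehnder conjecture for Liouville actions]{The Hofer--Zehnder conjecture without non-degeneracy for Hamiltonian diffeomorphisms with Liouville actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
{\it Hofer and Zehnder conjectured that a Hamiltonian diffeomorphism of $\CP^n$ with finitely many periodic points has exactly $n+1$ of them. Shelukhin proved this when points are counted by the dimension of their local Floer homology, a count which can miss degenerate points. We prove the conjecture for the actual number of periodic points of a smooth map, provided that the actions of its homologically visible points form a Liouville vector, or more generally a vector which is not Diophantine of exponent $32n^2$. No non-degeneracy is assumed. The main step is to show that polynomially fast recurrence in the spectral norm forces the fixed set of every iterate to be a clean submanifold. For Diophantine actions we do not settle the conjecture. With no condition on the actions, we prove that no periodic point is tangent to the identity to order $2n+2$.}
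\end{abstract}

\maketitle

\section{Introduction and main results}

This paper has two aims. The first is to count the periodic points of a Hamiltonian diffeomorphism of $\CP^n$, including the degenerate ones which Floer homology does not see. The second, from which the first will follow, is to determine the structure of the periodic sets of a Hamiltonian diffeomorphism whose iterates return to the identity at a polynomial rate in the spectral norm. All maps and Hamiltonians below are of class $C^\infty$.

In \cite{Fra1} of 1992 and \cite{Fra2} of 1996, J. Franks proved that an area and orientation preserving homeomorphism of $S^2$ has either two or infinitely many periodic points. On p.~263 of \cite{HoZ} of 1994, H. Hofer and E. Zehnder proposed an extension to higher dimensions. For $\CP^n$ it reads as follows.

\medskip

{\bf (HZ)} {\it A Hamiltonian diffeomorphism of $\CP^n$ has either exactly $n+1$ or infinitely many periodic points.}

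\medskip

In \cite{GG3} of 2014, V. Ginzburg and B. G\"urel showed that one hyperbolic periodic point on $\CP^n$ forces infinitely many periodic points. In \cite{She} of 2022, E. Shelukhin proved that if $\vf$ has finitely many periodic points, then
\begin{equation}
\sum_{p\in\Fix(\vf^k)}\dim HF^{loc}(\vf^k,p)=n+1,\qquad\forall\ k\in\N, \label{1.1}
\end{equation}
where $HF^{loc}$ denotes local Floer homology. Other proofs and extensions can be found in \cite{All}, \cite{CGG1}, \cite{AtL} and \cite{BaX}. The identity (\ref{1.1}) gives (HZ) for maps with only non-degenerate periodic points. It says nothing about periodic points with trivial local Floer homology, such as those of birth-death type. The theorems of E. \c Cineli, V. Ginzburg and B. G\"urel on the Reeb version of (HZ) in \cite{CGG3} and \cite{CGG4} likewise assume non-degeneracy or homological visibility. In \cite{AbM} of 2026, M. Abreu and L. Macarini conjectured in the Reeb setting that finiteness of the set of closed orbits already implies non-degeneracy.

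To state our result, normalize the Fubini--Study form so that a line has area $1$. Suppose that $\vf$ has finitely many periodic points. Choose $k\in\N$ such that $\vf^k$ fixes all of them, and such that $1$ is the only root of unity which occurs as an eigenvalue of $D\vf^k$ at these points. Call a periodic point $p$ {\it essential} if $HF^{loc}(\vf^k,p)\ne0$. By (\ref{1.1}) we can list the essential points as $p_0,\ldots,p_n$, allowing repetitions. Choose a Hamiltonian generating $\vf^k$, and let $a(p)\in\R/\Z$ be the action of the orbit through $p$.

\medskip

{\bf Definition 1.1.} {\it We call
$$ \alpha=(a(p_1)-a(p_0),\ldots,a(p_n)-a(p_0))\in\R^n/\Z^n $$
an {\rm action vector} of $\vf$. Write $\|\cdot\|$ for the distance to $0$ in $\R^n/\Z^n$ in the maximum norm. A vector $\alpha$ is {\rm $\tau$-Diophantine} if $\inf_{q\in\N}q^\tau\|q\alpha\|>0$. It is {\rm Liouville} if it is $\tau$-Diophantine for no $\tau$.}

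\medskip

For a linear rotation and $k=1$, this is the vector of rotation numbers at a fixed point, up to sign. The points which (\ref{1.1}) misses play no role in the definition.

\medskip

{\bf Theorem 1.2.} {\it Let $\vf$ be a Hamiltonian diffeomorphism of $\CP^n$ with finitely many periodic points. Suppose that an action vector of $\vf$ is not $32n^2$-Diophantine, for example that it is Liouville. Then $\vf$ has exactly $n+1$ periodic points. Each of them is a fixed point, at which $D\vf$ is diagonalizable over $\C$ and has only eigenvalues of modulus one which are not roots of unity.}

\medskip

Theorem 1.2 follows from a result which holds on more manifolds and needs no finiteness assumption. For a $1$-periodic Hamiltonian $H$ we denote by $H^q$ the same function regarded as $q$-periodic, and by $\ga(H^q)$ its spectral norm (cf. Section 2).

\medskip

{\bf Theorem 1.3.} {\it Let $(M^{2n},\om)$ be a closed, simply connected, monotone symplectic manifold, and let $\vf$ be the time-one map of a Hamiltonian $H$ on $M$. Suppose that
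\begin{equation}
\liminf_{q\to\infty}\ q^{32n^2}\ga(H^q)=0. \label{1.2}
\end{equation}
Then the following hold for every $k\in\N$.

(i) At every $p\in\Fix(\vf^k)$, the map $D\vf^k(p)$ is diagonalizable over $\C$ and its eigenvalues have modulus one.

(ii) Every component of $\Fix(\vf^k)$ is a closed submanifold, whose tangent space at $p$ is $\ker(D\vf^k(p)-I)$.

Consequently, either $\vf$ has exactly $\chi(M)$ periodic points, all of them fixed, or some iterate of $\vf$ fixes a submanifold of positive dimension.}

\medskip

In particular, a single isolated degenerate periodic point forces $\ga(H^q)\ge cq^{-32n^2}$ for some $c>0$ and all large $q$, even when its local Floer homology vanishes.

Arithmetic conditions have been used before in this subject. In \cite{Bra} of 2015, B. Bramham proved $C^0$-rigidity for pseudo-rotations of the disk with exponentially Liouville rotation number. In \cite{GG4} of 2018, Ginzburg and G\"urel extended this to $\CP^n$, and bounded the spectral norms of the iterates of a pseudo-rotation by the recurrence of its mean indices; see also \cite{JoS}. In \cite{GG4} the number $n+1$ of periodic points is part of the hypothesis. Here it is the conclusion, and a polynomial rate is enough. Lower bounds for the spectral norm coming from hyperbolic periodic points were obtained in \cite{CGG2}.

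We do not prove (HZ) in full. The vectors covered by Theorem 1.2 form a dense $G_\delta$ set, but this set has measure zero. For the remaining vectors we obtain only the following restriction on a possible extra periodic point.

\medskip

{\bf Theorem 1.4.} {\it Let $\vf$ be a Hamiltonian diffeomorphism of $\CP^n$ with finitely many periodic points. Suppose that $\vf^j(z)=z+O(|z|^K)$ in a chart centered at a periodic point, where $j,K\in\N$. Then $K\le2n+1$.}

\medskip

The proof of Theorem 1.3 consists of three steps, carried out at a fixed point $p$ along a sequence of integers $q$ realizing (\ref{1.2}).

{\bf Step A.} We compose $\vf^q$ with the conjugates $\psi_s$ of one non-degenerate map. If $D\vf(p)$ has an expanding direction, then $\psi_s\circ\vf^q$ has a fixed point near $p$ whose action varies with $s$. A crossing energy estimate, of the kind introduced in \cite{GG3} but with a polynomial bound, shows that this action stays close to a discrete set independent of $s$. This is a contradiction.

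{\bf Step B.} By the energy-capacity inequality, $\vf^q$ displaces no ball of radius much larger than $\ga(H^q)^{1/2}$. Comparing $\vf^q$ with its linearization then gives $D\vf(p)^q\to I$.

{\bf Step C.} On the Lyapunov--Schmidt manifold of $p$, we consider the points which move by at most a small multiple of $q^{-2}$ and at which the derivative is almost of the same type as at $p$. The energy-capacity inequality improves both bounds at every such point. Hence they spread over a piece of the manifold whose size is independent of $q$, and this piece must consist of fixed points. The argument is modelled on the classical fact that a smooth periodic map has a clean fixed set. It does not use any finite order of vanishing at $p$.

\medskip

We write $\N$ for the positive integers and use the field $\Z/2$ for all homology groups. The constants $c,C,C_0,C_1,\ldots$ are positive and independent of $q$, and their meaning may change from one proof to the next.

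Section 2 collects the facts from Floer theory that we use. Section 3 carries out Steps A and B. Section 4 contains Step C and the proof of Theorem 1.3. Theorems 1.2 and 1.4 are proved in Section 5.

\section{Spectral invariants and filtered Floer homology}

Let $(M,\om)$ be as in Theorem 1.3. The group $\Gamma=\om(\pi_2(M))\subset\R$ is discrete. For a $T$-periodic Hamiltonian $P$, the action of a $T$-periodic loop $x$ with capping disk $u$ is
$$ \A_P(x,u)=\int_0^TP(t,x(t))\,dt-\int u^*\om. $$
Its critical points are the capped $T$-periodic orbits. We denote its set of critical values by $\Spec(P)$, and the Floer homology in an action interval $I$ by $HF^I(P)$. If $P$ is non-degenerate, then $\Spec(P)$ is a finite union of cosets of $\Gamma$.

After reparametrizing time we may assume that all Hamiltonians vanish near integer times. Then $P\#F$ denotes concatenation, with $P$ first, and $\bar P$ generates the inverse path. For a nonzero quantum homology class $b$, let $c(b,P)$ be the spectral invariant. The spectral norm is
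$$ \ga(P)=c([M],P)+c([M],\bar P)\ge0. $$

\medskip

{\bf Lemma 2.1.} (cf. \cite{Oh}, \cite{EnP} and \cite{GG1}) {\it The number $c(b,P)$ is $C^0$-continuous in $P$, and
\begin{equation}
c(b*b',P\#F)\le c(b,P)+c(b',F). \label{2.1}
\end{equation}
In particular $\ga(H^{kq})\le k\ga(H^q)$. If the $T$-periodic orbits of $P$ are isolated, then $c(b,P)$ is the action of a capped orbit with nonzero local Floer homology.}

\medskip

{\bf Lemma 2.2.} (Energy-capacity inequality, cf. \cite{Ush}) {\it If the time-$T$ map of $P$ displaces a closed Euclidean ball of radius $r$ in a Darboux chart, then $\ga(P)\ge\pi r^2$.}

\medskip

The next statement is the interleaving of A. Kislev and E. Shelukhin. Its two arrows are the pair-of-pants products with cycles of nearly minimal action which represent $[M]$ for $\bar P$ and for $P$.

\medskip

{\bf Lemma 2.3.} (cf. \cite{KiS}) {\it Let $F$ and $G=P\#F$ be non-degenerate, and put $c_-=c([M],\bar P)$. For $\ep>0$ and a bounded interval $I$, the natural map $HF^I(G)\to HF^{I+\ga(P)+2\ep}(G)$ factors as
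$$ HF^I(G)\longrightarrow HF^{I+c_-+\ep}(F)\longrightarrow HF^{I+\ga(P)+2\ep}(G), $$
whenever the end points of the intervals avoid the respective spectra.}

\medskip

We also need the mean value estimate for the Floer equation
$$ \partial_ru+J(\partial_tu-X_G(u))=0,\qquad u:\R\times\R/T\Z\to M. $$
It is local on the cylinder, so its constants do not depend on $T\ge1$.

\medskip

{\bf Lemma 2.4.} (cf. \cite{Sal}, \cite{Bra} and \cite{GG4}) {\it Let $(G,J)$ range over a family with uniformly bounded derivatives of each order. There are $E_0,C>0$, independent of $T\ge1$, such that every solution of energy $E\le E_0$ satisfies $|\partial_ru|\le CE^{1/4}$ everywhere.}

\medskip

Let $x$ be a non-degenerate capped orbit of $G$, and fix $J$. We call $x$ {\it $\sigma$-isolated} if the following holds for all $(G',J')$ sufficiently $C^\infty$-close to $(G,J)$: every Floer cylinder of positive finite energy with an end at the continuation of $x$ has energy greater than $\sigma$.

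\medskip

{\bf Lemma 2.5.} {\it Let $F$ be non-degenerate, and let $x$ be a $\sigma$-isolated capped orbit of $G=P\#F$ with action $a$. If $\ga(P)<\sigma$, then
$$ {\rm dist}\,\big(a+c([M],\bar P),\ \Spec(F)\big)\le\ga(P). $$}

{\bf Proof.} By Lemma 2.1 we may perturb $P$ so that $G$ is non-degenerate, and pass to the limit afterwards. Choose a regular $J'$ close to $J$. Write $\ga=\ga(P)$, take a generic $\ep>0$ with $\ga+3\ep<\sigma$, and put $I=(a-\ga-3\ep,a+\ep)$.

Both $I$ and $I+\ga+2\ep$ contain $a$ and lie in $(a-\sigma,a+\sigma)$. No Floer cylinder joins $x$ to another generator with action in the last interval. Hence $x$ spans a direct summand of both complexes, and the natural map between them is the identity on this summand. By Lemma 2.3 we get $HF^{I+c_-+\ep}(F)\ne0$. Thus $\Spec(F)$ meets $I+c_-+\ep$. Now let $\ep\to0$. \hb

\section{Linearization at the fixed points of a recurrent map}

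In this section and the next, $H$ and $\vf$ are as in Theorem 1.3. We fix an infinite set $\Qq\subset\N$ along which
\begin{equation}
\ga_q:=\ga(H^q)=o(q^{-32n^2}). \label{3.1}
\end{equation}
The integer $q$ is always a large element of $\Qq$, and limits are taken along $\Qq$. We also fix $p\in\Fix(\vf)$ and a Darboux chart in which $p=0$. Put $L=D\vf(0)$.

\medskip

{\bf Proposition 3.1.} {\it Every eigenvalue of $L$ has modulus one.}

\medskip

{\bf Proof.} Suppose not. Split $\R^{2n}=E^-\oplus E^+\oplus E^0$ into the sums of generalized eigenspaces for the eigenvalues of modulus less than, greater than and equal to one. The space $E^0$ is symplectic, say of dimension $2m$, and it is $\om$-orthogonal to $E^-\oplus E^+$. The spaces $E^\pm$ are nonzero, isotropic and dual to each other. Choose $e_\pm\in E^\pm$ with $\om(e_-,e_+)=1$, and put $e=e_-+e_+$. The restriction $L_0=L|_{E^0}$ satisfies
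\begin{equation}
\|L_0^k\|\le Cq^{2n-1},\qquad 0\le k\le q. \label{3.2}
\end{equation}
We reach a contradiction in four steps.

\medskip

{\bf Step 1.} {\it A linear problem with polynomially bounded inverse.}

Let $J_0$ be a compatible complex structure on $E^0$. In the splitting of $E^0\otimes\C$ into eigenspaces of $J_0$, we have $e^{tJ_0}={\rm diag}(\zeta I,\zeta^{-1}I)$ with $\zeta=e^{it}$. A symplectic map of $E^0$ takes the form
$$ S=\begin{pmatrix}U&V\\ \bar V&\bar U\end{pmatrix},\qquad UU^*-VV^*=I, $$
so that $|\det U|\ge1$. Now $\det(I-e^{tJ_0}S)$ is a Laurent polynomial in $\zeta$ with exponents in $[-m,m]$, and its coefficient of $\zeta^m$ is $(-1)^m\det U$. Fix $2m+1$ equally spaced points on the unit circle, all different from $1$. By discrete Fourier inversion, the polynomial has modulus at least $1$ at one of them.

Apply this to $S=L_0^q$ and pass to a subsequence of $\Qq$. We obtain one symplectic map $A_0$ of $E^0$, without eigenvalue $1$, such that
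\begin{equation}
|\det(I-A_0L_0^q)|\ge1,\qquad\forall\ q\in\Qq. \label{3.3}
\end{equation}
If $m=0$ there is nothing to choose. Let $A$ be the symplectic map equal to $A_0$ on $E^0$ and to $-I$ on $E^-\oplus E^+$.

Give the space of sequences $z=(z_0,\ldots,z_q)\in(\R^{2n})^{q+1}$ the norm $\|z\|=\max_k|z_k|$, and define
$$ \D z=(z_1-Lz_0,\ \ldots,\ z_q-Lz_{q-1},\ z_0-Az_q). $$
The equation $\D z=(f_0,\ldots,f_q)$ is equivalent to
\begin{equation}
(I-AL^q)z_0=f_q+A\sum_{j<q}L^{q-1-j}f_j,\qquad z_k=L^kz_0+\sum_{j<k}L^{k-1-j}f_j. \label{3.4}
\end{equation}
It splits along $E^-\oplus E^+\oplus E^0$. On $E^-$ the powers of $L$ decay exponentially, so the inverse is bounded independently of large $q$. The same holds on $E^+$, where we solve backwards from $z_q$. On $E^0$, Cramer's rule together with (\ref{3.2}) and (\ref{3.3}) gives $\|(I-A_0L_0^q)^{-1}\|\le Cq^{(2n-1)^2}$. Since $(2n-1)^2+2n+(2n-1)=4n^2$, we obtain from (\ref{3.4})
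\begin{equation}
\|\D^{-1}\|\le B:=C_0q^{4n^2}. \label{3.5}
\end{equation}
Note that $\ga_q=o(B^{-8})$ by (\ref{3.1}).

Let $z^*=\D^{-1}(0,\ldots,0,2e)$. It has no component in $E^0$. The $E^-$-component of $z_0^*$ is $2(I+L^q)^{-1}e_-$, and the $E^+$-component of $z_q^*$ is $2(I+L^{-q})^{-1}e_+$. Hence
\begin{equation}
\|z^*\|\le C,\qquad z^*_0\to2e_-,\qquad z^*_q\to2e_+. \label{3.6}
\end{equation}

\medskip

{\bf Step 2.} {\it A family of closed orbits.}

The symplectic group is connected and $A$ has no eigenvalue $1$. So there is a non-degenerate $1$-periodic Hamiltonian $F_0$ whose time-one map $\psi_0$ equals $A$ near $0$. To get it, cut off a path of quadratic Hamiltonians and then perturb the resulting map away from $0$.

Let $K$ be an autonomous Hamiltonian whose flow $\tau_s$ is the translation by $se$ near $0$ for small $s$. Thus $K(z)=\pm\om(e,z)$ near $0$, with the sign fixed by the convention for Hamiltonian vector fields. Put $F_s(t,\cdot)=F_0(t,\tau_s^{-1}(\cdot))$. Then
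\begin{equation}
\Spec(F_s)=\Spec(F_0), \label{3.7}
\end{equation}
and the time-one map $\psi_s=\tau_s\psi_0\tau_s^{-1}$ of $F_s$ satisfies $\psi_s(z)=Az+2se$ for small $z$ and $s$.

Let $G_s=H^q\#F_s$, which is $(q+1)$-periodic. Its closed orbits which lie near $0$ at all integer times correspond to the zeros of
\begin{align*}
\Phi_s(z)&=(z_1-\vf(z_0),\ \ldots,\ z_q-\vf(z_{q-1}),\ z_0-\psi_s(z_q))\\
&=\D z-R(z)-(0,\ldots,0,2se).
\end{align*}
Here $R(0)=0$ and $\|DR(z)\|\le C_1\|z\|$. Put
$$ \rho=\frac1{2C_1B},\qquad \delta=\frac1{qB}. $$
On the ball $\|z\|\le\rho$ the map $\D^{-1}R$ is $\frac12$-Lipschitz. Hence $D\Phi_s$ is invertible there, and
\begin{equation}
\|z-z'\|\le2B\,\|\Phi_s(z)-\Phi_s(z')\|,\qquad\|z\|,\|z'\|\le\rho. \label{3.8}
\end{equation}
For $0\le s\le\delta$, the map $z\mapsto sz^*+\D^{-1}R(z)$ is a contraction of this ball. Its fixed point $z(s)$ depends smoothly on $s$ and satisfies
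\begin{equation}
\|z(s)\|\le2s\|z^*\|\le\frac\rho4,\qquad\|z(s)-sz^*\|\le CBs^2\le\frac{Cs}q. \label{3.9}
\end{equation}
It defines a non-degenerate closed orbit $x_s$ of $G_s$. We cap these orbits continuously in $s$, and denote their actions by $a(s)$.

\medskip

{\bf Step 3.} {\it The orbits $x_s$ are $\sigma$-isolated for $\sigma=cB^{-8}$.}

Fix a time-independent compatible $J$. The Hamiltonians $G_s$ have derivatives bounded independently of $q$ and $s$. Let $u$ be a Floer cylinder of energy $E\le\sigma$ with an end at $x_s$, and put $w(r)=(u(r,0),\ldots,u(r,q))$. By Lemma 2.4 we have $|\partial_tu-X_{G_s}(u)|\le CE^{1/4}$. Gronwall's inequality on each unit time interval gives
$$ \|\Phi_s(w(r))\|\le C_2E^{1/4}\qquad\hbox{whenever }\|w(r)\|\le\rho. $$
Take $\sigma=(\rho/(8BC_2))^4$, which has the form $cB^{-8}$. Then (\ref{3.8}) and (\ref{3.9}) show that $\|w(r)\|\le\rho$ implies $\|w(r)\|\le\rho/2$.

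Since $w(r)$ tends to $z(s)$ at one end, it stays in the smaller ball for all $r$. By (\ref{3.8}), the other end of $u$ is the same closed orbit. Therefore $E\in\Gamma$, and so $E=0$ for large $q$.

For fixed $q$, a sufficiently small perturbation of $(G_s,J)$ changes $\Phi_s$ arbitrarily little in $C^1$. So the argument also applies to such perturbations, after decreasing $c$.

\medskip

{\bf Step 4.} {\it The variation of the action.}

By the antisymmetry of the Poisson bracket, $\partial_sF_s=-dF_s(X_K)=dK(X_{F_s})$. Since $x_s$ is a critical point of $\A_{G_s}$, it follows that
$$ a'(s)=\int_0^1\partial_sF_s(t,x_s(q+t))\,dt=K(z_0(s))-K(z_q(s)). $$
We have $\om(e,e_--e_+)=-2$. Hence (\ref{3.6}) and (\ref{3.9}) give $a'(s)=\mp(4+o(1))s$, uniformly for $s\in[0,\delta]$. Therefore
\begin{equation}
|a(\delta)-a(0)|=(2+o(1))\,\delta^2. \label{3.10}
\end{equation}

On the other hand $\ga_q<\sigma$ for large $q$. We apply Lemma 2.5 with $P=H^q$ at $s=0$ and at $s=\delta$. The shift $c([M],\bar P)$ is the same in both cases. By (\ref{3.7}), the number $a(\delta)-a(0)$ is within $2\ga_q$ of a difference of two elements of $\Spec(F_0)$. Such a difference is either zero or at least a fixed positive number in absolute value. Since $\delta\to0$ and $\ga_q=o(\delta^2)$, both possibilities contradict (\ref{3.10}). \hb

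\medskip

{\bf Proposition 3.2.} {\it We have $L^q\to I$ along $\Qq$. In particular, $L$ is diagonalizable over $\C$.}

\medskip

{\bf Proof.} Put $Q=q^{2n}$ and $\delta=Q^{-4}$. By Proposition 3.1 we have $\sum_{k\le q}\|L^k\|\le CQ$. Write $\vf(y)=Ly+R(y)$ with $|R(y)|\le C|y|^2$. Then
$$ \vf^k(y)=L^ky+\sum_{j<k}L^{k-1-j}R(\vf^j(y)). $$
For $|y|\le2\delta$ and $k\le q$, induction on $k$ gives
\begin{equation}
|\vf^k(y)|\le C_1Q\delta,\qquad|\vf^k(y)-L^ky|\le C_2Q^3\delta^2=C_2\delta/Q. \label{3.11}
\end{equation}

Suppose that $\|L^q-I\|\ge\kappa$ for some $\kappa\in(0,1]$ and infinitely many $q\in\Qq$. Choose a unit vector $\xi$ at which the norm of $L^q-I$ is attained. For $y$ in the ball of radius $\kappa\delta/4$ about $\delta\xi$, we get from (\ref{3.11})
$$ |\vf^q(y)-y|\ge\frac34\|L^q-I\|\,\delta-\frac{C_2\delta}Q>\frac{\kappa\delta}2. $$
So this ball is displaced. Lemma 2.2 yields $\ga_q\ge c\delta^2=cq^{-16n}$, contrary to (\ref{3.1}). Hence $L^q\to I$.

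A nontrivial Jordan block with an eigenvalue of modulus one would give $\|L^q\|\to\infty$. So there is no such block. \hb

\section{Proof of Theorem 1.3}

We keep the notation of Section 3.

\medskip

{\bf Proposition 4.1.} {\it Near $p$, the set $\Fix(\vf)$ is a submanifold with tangent space $\ker(L-I)$ at $p$.}

\medskip

{\bf Proof.} This is clear if $1$ is not an eigenvalue of $L$, so we assume that it is. For $y$ near $0$ put
$$ v(y)=\vf(y)-y,\qquad L_y=D\vf(y). $$
For each eigenvalue $\lambda$ of $L$, let $\Pi_\lambda(y)$ be the Riesz projector of $L_y$ for its eigenvalues near $\lambda$. These projectors depend continuously on $y$ and commute with $L_y$. Define
$$ S_y=\sum_\lambda\lambda\,\Pi_\lambda(y),\qquad X_y=S_y^{-1}L_y-I. $$
By Propositions 3.1 and 3.2 we have $|\lambda|=1$, $\lambda^q\to1$ and $X_0=0$. Choose $K\ge1$ with $\sum_\lambda\|\Pi_\lambda(y)\|\le K$ near $0$. Then, uniformly in $y$,
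\begin{equation}
L_y^k=S_y^k(I+X_y)^k,\qquad\|S_y^k\|\le K\quad\forall\ k\in\Z,\qquad\|S_y^q-I\|\to0. \label{4.1}
\end{equation}

Since $L$ is diagonalizable, the implicit function theorem shows that
$$ (I-\Pi_1(0))\,v(y)=0 $$
defines a submanifold near $0$, tangent at $0$ to $\ker(L-I)$. It contains all fixed points near $0$. Let $N$ be a connected neighborhood of $0$ in this submanifold, so small that (\ref{4.1}) holds on it and $\|\Pi_1(y)-\Pi_1(0)\|\le\frac12$ on it. Then
\begin{equation}
|\Pi_1(y)v(y)|\ge\frac12|v(y)|,\qquad\forall\ y\in N. \label{4.2}
\end{equation}
The set $N$ does not depend on $q$. We have to show that $v=0$ on $N$.

Choose $C_1\ge1$ such that $|\vf(y+u)-\vf(y)-L_yu|\le C_1|u|^2$ for $y\in N$ and small $u$. Put
$$ C_2=32K^3C_1,\qquad\theta=\frac1{16KC_2}, $$
and define
$$ N_q=\{y\in N\ |\ q^2|v(y)|\le\theta,\ \ q\|X_y\|\le\theta\}. $$

\medskip

{\bf Claim.} {\it As $q\to\infty$ in $\Qq$, both $q^2|v(y)|$ and $q\|X_y\|$ tend to $0$, uniformly for $y\in N_q$.}

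\medskip

In fact, let $y\in N_q$ and put $\beta=q^2|v(y)|$. By (\ref{4.1}), for $0\le k\le q$ we have
\begin{equation}
\|(I+X_y)^k-I\|\le e^\theta-1\le\frac12,\qquad\|L_y^k\|\le2K. \label{4.3}
\end{equation}
For $|\xi|\le\theta$, put $w=y+\xi/q$ and $u_k=\vf^k(w)-y$. Then
$$ u_k=L_y^ku_0+\sum_{j<k}L_y^{k-1-j}\big(v(y)+R_j\big),\qquad|R_j|\le C_1|u_j|^2. $$
Put $t=|\xi|+\beta\le2\theta$. If $q|u_j|\le4Kt$ for all $j<k\le q$, then
$$ q|u_k|\le2Kt+C_2t^2\le4Kt. $$
So this bound holds for all $k\le q$. Taking $k=q$, we obtain
\begin{equation}
\big|\,q(\vf^q(w)-w)-(L_y^q-I)\xi-b\,\big|\le C_2(|\xi|+\beta)^2, \label{4.4}
\end{equation}
where $b=q\sum_{k<q}L_y^kv(y)$.

Since $q^2\ga_q\to0$, we can choose $\rho=\rho_q\to0$, independent of $y$, with $\rho>0$ and $\pi(\rho/q)^2>\ga_q$. By Lemma 2.2, $\vf^q$ displaces no ball of radius $\rho/q$. Thus for each $\xi$ with $|\xi|\le\sqrt\rho$ there is $\xi'$ with $|\xi'-\xi|\le\rho$ such that $w'=y+\xi'/q$ satisfies $q|\vf^q(w')-w'|\le2\rho$. Applying (\ref{4.4}) to $\xi'$ and using (\ref{4.3}), we get
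\begin{equation}
|(L_y^q-I)\xi+b|\le C_3\rho+2C_2\beta^2\le C_3\rho+\frac\beta{8K},\qquad\forall\ |\xi|\le\sqrt\rho, \label{4.5}
\end{equation}
where $C_3=2K+3+8C_2$.

Next we bound $b$ from below. We have $\Pi_1(y)L_y^k=(I+X_y)^k\Pi_1(y)$. So (\ref{4.2}) and (\ref{4.3}) give
$$ K|b|\ge|\Pi_1(y)b|\ge\frac{q^2}2|\Pi_1(y)v(y)|\ge\frac\beta4. $$
Together with (\ref{4.5}) for $\xi=0$, this yields
\begin{equation}
\beta\le8KC_3\rho. \label{4.6}
\end{equation}
This is the first half of the Claim.

By (\ref{4.6}), the right-hand side of (\ref{4.5}) is at most $2C_3\rho$. Subtracting the case $\xi=0$ from the case $|\xi|=\sqrt\rho$ gives $\|L_y^q-I\|\le4C_3\sqrt\rho$. By (\ref{4.1}) it follows that $\|(I+X_y)^q-I\|\to0$ uniformly. With $x=q\|X_y\|\le\theta$, the binomial formula gives
$$ \|(I+X_y)^q-I\|\ge x-(e^x-1-x)\ge\frac x2. $$
Hence $x\to0$ uniformly, and the Claim is proved.

\medskip

The set $N_q$ is closed in $N$ and contains $0$. By the Claim, for large $q$ both of its defining inequalities are strict at each of its points, so it is also open in $N$. Since $N$ is connected, $N_q=N$ for all large $q\in\Qq$. Thus $|v|\le\theta q^{-2}$ on $N$ for arbitrarily large $q$, and $v=0$ on $N$. \hb

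\medskip

{\bf Proof of Theorem 1.3.} By Lemma 2.1, the condition (\ref{1.2}) for $H$ implies the same condition for the Hamiltonian $H^k$, rescaled to period one. So (i) and (ii) follow from Propositions 3.1, 3.2 and 4.1 applied to $\vf^k$.

Suppose that no set $\Fix(\vf^k)$ has a component of positive dimension. By (ii), every fixed point $p$ of every iterate $\vf^k$ is non-degenerate. By (i), each eigenvalue of $D\vf^k(p)$ is $-1$ or belongs to a pair of non-real conjugate numbers. Hence $\det(I-D\vf^k(p))>0$. The Lefschetz formula now gives
$$ \#\Fix(\vf^k)=\chi(M),\qquad\forall\ k\in\N. $$
Since $\Fix(\vf)\subset\Fix(\vf^k)$, these sets all coincide. \hb

\section{Proofs of Theorem 1.2 and Theorem 1.4}

Let $\vf$ be a Hamiltonian diffeomorphism of $\CP^n$ with finitely many periodic points. Let $k$ and $\alpha$ be as in Definition 1.1, and let $H$ be the chosen Hamiltonian with time-one map $\vf^k$.

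The following lemma is a version, in terms of actions, of the spectral norm estimate of \cite{GG4}. We give the proof because we do not yet know that $\vf$ has only $n+1$ periodic points. Choosing an iterate at which the data of finitely many orbits recur simultaneously is also the principle behind the common index jump theorem of Y. Long and C. Zhu \cite{LoZ}.

\medskip

{\bf Lemma 5.1.} {\it If $2(n+1)\|q\alpha\|<1$, then $\ga(H^{(n+1)q})\le2(n+1)\|q\alpha\|$.}

\medskip

{\bf Proof.} Let $h$ be the hyperplane class, which is invertible in quantum homology. Put $P=H^q$ and $c_j=c(h^j,P)$ for $j\in\Z$. We use three standard relations (cf. \cite{EnP} and \cite{GG4}):
\begin{equation}
c_{j+1}\le c_j,\qquad c_{j+n+1}=c_j-1,\qquad c(h^{-j},\bar P)=-c_{j+n}. \label{5.1}
\end{equation}
They hold for every Hamiltonian. They come from (\ref{2.1}), from the quantum relation for $h^{n+1}$, and from Poincar\'e duality, respectively.

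By the choice of $k$, no eigenvalue of $D\vf^k$ other than $1$ at a periodic point is a root of unity. In this situation $HF^{loc}(\vf^{kq},p)$ is isomorphic to $HF^{loc}(\vf^k,p)$ up to a shift of degree, by the persistence theorem of \cite{GG2}. So by Lemma 2.1, each $c_j$ is congruent modulo $\Z$ to $qa(p_i)$ for some $i$.

Put $\ep=2\|q\alpha\|$. Then every gap $c_j-c_{j+1}$ is within $\ep$ of an integer. By (\ref{5.1}) the gaps are non-negative, and any $n+1$ consecutive gaps add up to $1$. Since $(n+1)\ep<1$, some gap $c_{j-1}-c_j$ is at least $1-\ep$. For this $j$ we have $c_j-c_{j+n}\le\ep$. Finally, (\ref{2.1}) and (\ref{5.1}) give
\begin{align*}
\ga(H^{(n+1)q})&=c\big(h^{j(n+1)},H^{(n+1)q}\big)+c\big(h^{-j(n+1)},\overline{H^{(n+1)q}}\big)\\
&\le(n+1)\big(c(h^j,P)+c(h^{-j},\bar P)\big)\\
&=(n+1)(c_j-c_{j+n})\le(n+1)\ep.
\end{align*}
This proves the lemma. \hb

\medskip

{\bf Proof of Theorem 1.2.} By hypothesis $\inf_qq^{32n^2}\|q\alpha\|=0$. If $\|q\alpha\|$ vanishes for some $q$, then it vanishes for all multiples of $q$. So in every case the lower limit as $q\to\infty$ is zero. By Lemma 5.1, the Hamiltonian $H$ satisfies (\ref{1.2}).

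Apply Theorem 1.3 to $\vf^k$. This map has the same finite set of periodic points as $\vf$. So their number is $\chi(\CP^n)=n+1$. At each of them $D\vf^k$ is diagonalizable with eigenvalues of modulus one, and by (ii) none of these eigenvalues is a root of unity.

The same properties then hold for $D\vf$ at each fixed point of $\vf$. Hence every fixed point of $\vf$ has Lefschetz index $1$, and $\#\Fix(\vf)=n+1$. So all periodic points are fixed. \hb

\medskip

For Theorem 1.4 we need a lower bound which improves as the order of tangency grows.

\medskip

{\bf Lemma 5.2.} {\it Let $\psi$ be the time-one map of a Hamiltonian $F$. Suppose that in a Darboux chart $v(z)=\psi(z)-z$ satisfies $v(z)=O(|z|^K)$ for an integer $K\ge2$, and that $v$ vanishes identically on no neighborhood of $0$. Then $\ga(F^q)\ge cq^{-2/(K-1)}$ for all large $q\in\N$.}

\medskip

{\bf Proof.} The function $r\mapsto\max_{|z|\le r}|v(z)|$ is continuous, positive for $r>0$, and $O(r^K)$. So for every small $\ell>0$ there is a small $r\ge c_1\ell$, where $c_1\in(0,1]$ is fixed, at which this function equals $\ell^K$. Choose $y$ with $|y|\le r$ and $|v(y)|=\ell^K$.

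The point $y$ lies in a closed ball of radius $c_1\ell$ contained in $\{|z|\le r\}$. On that ball $|v|\le\ell^K$. So the Taylor polynomial of $v$ at $y$ of degree $K-1$ is $O(\ell^K)$ there. All norms on the space of polynomials of degree at most $K-1$ are equivalent. After rescaling by $\ell$, this gives $\|D^iv(y)\|\le C\ell^{K-i}$ for $i<K$. Taylor's formula then yields
\begin{equation}
\|Dv(z)\|\le C_1\ell^{K-1},\qquad|z-y|\le\ell, \label{5.2}
\end{equation}
with $C_1\ge1$ independent of $\ell$.

Put $\theta=1/(8C_1)$. For large $q$ choose $\ell=(\theta/q)^{1/(K-1)}$, so that $q\ell^K=\theta\ell$. By (\ref{5.2}) we have $|v(z)-v(y)|\le\ell^K/4$ when $|z-y|\le2\theta\ell$.

Let $|w-y|\le\theta\ell/4$. By induction on $i\le q$, the points $\psi^i(w)$ stay within $2\theta\ell$ of $y$ and satisfy
$$ |\psi^i(w)-w-iv(y)|\le i\ell^K/4. $$
Hence $|\psi^q(w)-w|\ge3\theta\ell/4$. So $\psi^q$ displaces the ball of radius $\theta\ell/4$ about $y$, and Lemma 2.2 gives the result. \hb

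\medskip

{\bf Proof of Theorem 1.4.} We may assume that $K\ge2$, and we choose the integer $k$ of Definition 1.1 to be a multiple of $j$. Then $\vf^k(z)=z+O(|z|^K)$ as well. This property does not depend on the chart, so we may use a Darboux chart. Since the fixed point is isolated, Lemma 5.2 applies to $H$.

By Dirichlet's theorem, $\|q\alpha\|\le q^{-1/n}$ for infinitely many $q$. For large such $q$, Lemmas 5.1 and 5.2 give
$$ c\,((n+1)q)^{-2/(K-1)}\le\ga(H^{(n+1)q})\le2(n+1)q^{-1/n}. $$
Therefore $2/(K-1)\ge1/n$, that is, $K\le2n+1$. \hb

\end{document}
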